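\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Sp{\mathbb S^{d-1}}
\def\D{\mathbb D}
\def\A{\mathbb A}
\def\K{\mathcal K}
\def\one{\mathbf 1}
\def\wh{\widehat}

\begin{document}

\title{Sharp growth of Christ--Journ\'e commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the norm of the Christ--Journ\'e commutator grows with its order $n$. For every Calder\'on--Zygmund convolution kernel and all H\"older exponents bounded away from $1$, the norm is $O(n)$. This improves the bound $O(n^2\log^3 n)$ of Seeger, Smart and Street. For odd kernels, and in particular for the Calder\'on commutators, the norm is $O(\sqrt n)$. The kernels may be rough: an angular majorant in $L\log L$ suffices. Both rates are optimal, for each nonzero homogeneous kernel of the corresponding type.
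\end{abstract}

\maketitle

\section{Introduction}

The \emph{Christ--Journ\'e commutator} of order $n$ is the operator
\begin{equation}\label{E:CJ}
f\mapsto \operatorname{p.v.}\int_{\R^d}K(y-x)\prod_{i=1}^n m_{x,y}a_i\; f(y)\,dy,
\qquad m_{x,y}a=\int_0^1a(x+s(y-x))\,ds,
\end{equation}
where $K$ is a singular integral kernel on $\R^d$ and $a_1,\dots,a_n$ are complex-valued functions. For $d=1$ and $K(h)=1/h$ it is the $n$-th Calder\'on commutator. Such operators are the terms in power series expansions of nonlinear objects, the Cauchy integral on a Lipschitz graph being the model case. The growth of their norms in $n$ decides which series can be summed, and finding the true rate of growth is a long-standing problem.

For the Calder\'on commutators, Coifman, McIntosh and Meyer~\cite{CMM} proved the $L^2$ bound $O(n^4)\prod_i\|a_i\|_\infty$. Christ and Journ\'e~\cite{CJ} lowered this to $O(n^{1+\varepsilon})$, and obtained $O(n^{2+\varepsilon})$ for Calder\'on--Zygmund kernels in every dimension. For the Calder\'on commutators with real-valued $a_1=\dots=a_n$, a linear bound was announced by Mateu and Verdera; see~\cite{Verdera} and the later work~\cite{HMP}. Other approaches are due to Muscalu~\cite{Muscalu} and to Durcik and Roos~\cite{DR}, and rough homogeneous kernels were studied by Hofmann~\cite{Hofmann}. The best general result known to us is that of Seeger, Smart and Street~\cite{SSS}. Motivated by Bressan's problem on mixing flows, they allowed all the functions to lie in Lebesgue spaces with H\"older-related exponents, and proved the bound $O(n^2\log^3(2+n))$.

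We find the optimal rate in the same range of exponents. We work with the truncated forms
\[
\Lambda^{r,R}(f_1,\dots,f_{n+2})=\iint_{r<|y-x|<R}K(y-x)\prod_{i=1}^nm_{x,y}f_i\;f_{n+1}(y)f_{n+2}(x)\,dx\,dy .
\]
We assume that for some $0<\gamma\le 1/2$ and some $\omega\geq0$ in $L^1(\Sp)$,
\begin{equation}\label{E:size}
|K(t\theta)|\le \frac{\omega(\theta)}{t^d},\qquad
|K(t'\theta)-K(t\theta)|\le \frac{\omega(\theta)}{t^d}\Big(\frac{t'-t}{t}\Big)^{\gamma}
\end{equation}
whenever $\theta\in\Sp$ and $0<t\le t'\le 2t$, and that
\begin{equation}\label{E:cancel}
\Big|\int_{r<|h|<R}K(h)\,dh\Big|\le\|\omega\|_{L^1},\qquad 0<r<R<\infty .
\end{equation}
Every standard Calder\'on--Zygmund convolution kernel satisfies these conditions with a constant $\omega$. No angular regularity is required, so they also hold, with $\omega=d|\Omega|$, for
\begin{equation}\label{E:homogeneous}
K(h)=\frac{\Omega(h/|h|)}{|h|^d},\qquad \int_{\Sp}\Omega=0 .
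\end{equation}

\begin{theorem}\label{T:upper}
Let $d,n\ge1$ and $0<\delta\le1$. Let $1+\delta\le p_1,\dots,p_{n+2}\le\infty$ satisfy $\sum_i1/p_i=1$, and let $K$ satisfy \eqref{E:size} and \eqref{E:cancel}. Then, for all $0<r<R<\infty$,
\begin{equation}\label{E:main}
|\Lambda^{r,R}(f_1,\dots,f_{n+2})|\le C\,n\,\|\omega\|_{L\log L}\prod_{i=1}^{n+2}\|f_i\|_{p_i}.
\end{equation}
If $K$ is odd, then
\begin{equation}\label{E:main-odd}
|\Lambda^{r,R}(f_1,\dots,f_{n+2})|\le C\sqrt n\,\|\omega\|_{L^1}\prod_{i=1}^{n+2}\|f_i\|_{p_i}.
\end{equation}
The constant $C$ depends only on $d$, $\gamma$ and $\delta$.
\end{theorem}

For kernels of the form \eqref{E:homogeneous}, the hypothesis in \eqref{E:main} is the one under which Calder\'on and Zygmund~\cite{CZ} treated the case $n=0$. We are not aware of an earlier proof that the higher order operators \eqref{E:CJ} are bounded under this hypothesis, with any dependence on $n$. Our second result shows that neither power of $n$ can be lowered, whatever the homogeneous kernel and the exponents.

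\begin{theorem}\label{T:lower}
Let $K$ be given by \eqref{E:homogeneous} with $0\neq\Omega\in L\log L(\Sp)$. There is $c>0$ with the following property. For every sufficiently large $n$ there are functions $f_1,\dots,f_{n+2}$, bounded by $1$ and supported in one cube of side length $3$, such that the limit $\Lambda$ of $\Lambda^{r,R}(f_1,\dots,f_{n+2})$ as $r\to0$, $R\to\infty$ exists and
\[
|\Lambda|\ge c\,n\quad\text{if $\Omega$ is not odd},\qquad |\Lambda|\ge c\sqrt n\quad\text{if $\Omega$ is odd}.
\]
\end{theorem}

These functions satisfy $\prod_i\|f_i\|_{p_i}\le3^d$ for all exponents in Theorem~\ref{T:upper}. Thus the $n$-th Calder\'on commutator has multilinear norm comparable to $\sqrt n$, while the commutator built on the Beurling kernel has norm comparable to $n$. The examples are complex-valued, and we make no claim about the optimal rate over real-valued functions.

Our treatment of the kernel resembles the scheme by which Lin and Slav\'ikov\'a~\cite{LS} bound rough averages of triangular Hilbert transforms. They view a rough operator as a superposition of directional ones, and divide the frequencies, measured against the scale of the kernel, into three ranges. The low range belongs to the smooth theory. In the high range the average over directions gives exponential decay. In the middle range they separate the scales into residue classes and pass the difficulty from the kernel to an input function, at a logarithmic cost. We apply a similar division into three ranges to square functions built from averages over segments. It goes back in part to Duoandikoetxea and Rubio de Francia~\cite{DRdF}. To reach $L\log L$ we let the number of residue classes depend on the size of the kernel, a device familiar from the linear theory~\cite{AP}. For rough operators of Coifman--Meyer type, the class $L\log L$ was recently reached by Cen~\cite{Cen}.

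The dependence on $n$ comes from two further ingredients. The first is to replace the point values $f_{n+1}(y)$ and $f_{n+2}(x)$ by the averages $m_{x,y}f_{n+1}$ and $m_{x,y}f_{n+2}$. The resulting form belongs to the class studied in~\cite{SSS}. It is symmetric in all $n+2$ functions and vanishes for odd kernels. The error of the replacement can be estimated one line at a time, and it is $O(\sqrt n)$.

The second ingredient is a weighted Carleson estimate. If $|a_i|\le 1$, the product of the averages $w_i$ of the functions $a_i$ is exponentially small in $V=\sum_i(1-|w_i|^2)$. The same quantity $V$ bounds the total oscillation of $a_1,\dots,a_n$ at all finer scales. So, where the product matters, the $n$ functions together have only as much oscillation as one bounded function. This saves a full factor of $n$.

\medskip
Section~\ref{S:overview} reduces both theorems to three propositions, which are proved in Sections~\ref{S:line}--\ref{S:example}.

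\section{Overview of the proof}\label{S:overview}

Fix $K$, $r$ and $R$ as in Theorem~\ref{T:upper}. If the truncated kernel is replaced by any $K'\in L^1(\R^d)$, then the inequalities of Minkowski and H\"older bound the form by $\|K'\|_1\prod_i\|f_i\|_{p_i}$. We may therefore assume that the $f_i$ are bounded Borel functions of bounded support, and we may alter the kernel by a function of $L^1$ norm $O(\|\omega\|_{L^1})$.

Let $\beta\ge0$ be smooth and supported in $[1/2,2]$, with $\sum_{k\in\Z}\beta(2^{-k}t)=1$ for $t>0$. Let $\chi$ be a smooth radial function with integral $1$, supported in $\{1\le|h|\le2\}$, and put $\chi_k=2^{-kd}\chi(2^{-k}\cdot)$. Let $k_0\le k\le k_1$ be the integers with $r\le2^k\le R$; if there are none, there is nothing to prove. Define
\begin{gather*}
s_k=\sum_{j=k_0}^k\int\beta(2^{-j}|h|)K(h)\,dh,\qquad s_{k_0-1}=0,\\
K_k(h)=\beta(2^{-k}|h|)K(h)-s_k\chi_k(h)+s_{k-1}\chi_{k-1}(h).
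\end{gather*}
By \eqref{E:size} and \eqref{E:cancel} we have $|s_k|\lesssim\|\omega\|_{L^1}$, and $\sum_kK_k$ differs from the truncated kernel by $O(\|\omega\|_{L^1})$ in $L^1$. Each $K_k$ is supported in $\{2^{k-1}\le|h|\le2^{k+1}\}$ and has integral zero. After replacing $\omega$ by $\omega+\|\omega\|_{L^1}$, we have
\begin{equation}\label{E:Kk}
|K_k(t\theta)|\lesssim\frac{\omega(\theta)}{2^{kd}},\qquad
|K_k(t\theta)-K_k(t'\theta)|\lesssim\frac{\omega(\theta)}{2^{kd}}\Big(\frac{|t-t'|}{2^k}\Big)^\gamma .
\end{equation}
If $K$ is odd, then every $s_k$ is zero and every $K_k$ is odd.

The form with kernel $\sum_kK_k$ equals $\mathcal S+\mathcal M$, where
\begin{align*}
\mathcal S&=\sum_k\iint K_k(y-x)\prod_{i=1}^nm_{x,y}f_i\,
\big[f_{n+1}(y)f_{n+2}(x)-m_{x,y}f_{n+1}\,m_{x,y}f_{n+2}\big]\,dx\,dy,\\
\mathcal M&=\sum_k\iint K_k(y-x)\prod_{i=1}^{n+2}m_{x,y}f_i\,dx\,dy .
\end{align*}
In the next two propositions, $1<p<\infty$, the indices $i\ne j$ are arbitrary, and $|f_l|\le1$ for all $l\notin\{i,j\}$. The implicit constants depend only on $d$, $\gamma$ and $p$.

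\begin{proposition}\label{P:line}
We have $|\mathcal S|\lesssim\sqrt n\,\|\omega\|_{L^1}\|f_i\|_p\|f_j\|_{p'}$.
\end{proposition}

Proposition~\ref{P:line} uses no cancellation of the kernel. In Section~\ref{S:line} we deduce it from the $T(1)$ theorem on the real line.

\begin{proposition}\label{P:symmetric}
We have $|\mathcal M|\lesssim n\,\|\omega\|_{L\log L}\|f_i\|_p\|f_j\|_{p'}$.
\end{proposition}

Proposition~\ref{P:symmetric} uses no regularity of the kernel. It is proved in Section~\ref{S:symmetric}.

To obtain Theorem~\ref{T:upper}, take $p=1+\delta\le2$. The extreme points of the set of $\alpha\in[0,1/p]^{n+2}$ with $\sum_i\alpha_i=1$ are the permutations of $(1/p,1/p',0,\dots,0)$. The two propositions give \eqref{E:main} at these points. The multilinear Riesz--Thorin theorem extends it to their convex hull with the same constant. If $K$ is odd, then $\mathcal M=0$ because $m_{x,y}=m_{y,x}$, and \eqref{E:main-odd} follows in the same way.

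The lower bounds rest on the following proposition, which is proved in Section~\ref{S:example}.

\begin{proposition}\label{P:example}
Let $K$ be as in Theorem~\ref{T:lower}. There are $c>0$ and a unit cube $Q$ such that for all large $n$ there is a function $a$ with $|a|=1$ for which
\begin{equation}\label{E:u}
u(x)=\lim_{r\to0}\int_{r<|h|<1}K(h)(m_{x,x+h}a)^n\,dh
\end{equation}
exists in $L^1(Q)$. Moreover, $\|u\|_{L^1(Q)}\ge cn$ if $\Omega$ is not odd, and $\|u\|_{L^1(Q)}\ge c\sqrt n$ if $\Omega$ is odd.
\end{proposition}

For Theorem~\ref{T:lower}, take $f_1=\dots=f_n=a\one_{3Q}$ and $f_{n+1}=\one_{3Q}$, and choose $f_{n+2}$ with $|f_{n+2}|=\one_Q$ and $f_{n+2}u=|u|$ on $Q$. The region $|y-x|<1$ contributes $\|u\|_{L^1(Q)}$ to $\Lambda$, and the rest contributes $O(\|\Omega\|_{L^1})$.

Both upper bounds use an elementary property of the product. Let $\D^n$ be the closed unit polydisc in $\C^n$, and let $|\cdot|$ be the Euclidean norm. For $w\in\D^n$ put
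\[
F(w)=w_1\cdots w_n,\qquad V(w)=n-|w|^2\ge0 .
\]

\begin{lemma}\label{L:product}
Let $w,w'\in\D^n$ and $\xi,\eta\in\C^n$, and put $X=\sqrt n\,|w'-w|/(1+V(w))$. Then, with absolute constants,
\begin{gather}
|DF(w)\xi|\lesssim\frac{\sqrt n\,|\xi|}{1+V(w)},\qquad |D^2F(w)(\xi,\eta)|\lesssim\frac{n|\xi||\eta|}{(1+V(w))^2},\label{E:derivatives}\\
|F(w')-F(w)|\lesssim X,\qquad |F(w')-F(w)-DF(w)(w'-w)|\lesssim X^2.\label{E:taylor}
\end{gather}
\end{lemma}

\begin{proof}
We have $|w_l|\le\exp(-(1-|w_l|^2)/2)$. Hence a product of all but at most two of the $w_l$ has modulus at most $e^{1-V(w)/2}$. Together with $\sum_l|\xi_l|\le\sqrt n|\xi|$, this gives \eqref{E:derivatives}.

The function $V$ is $2\sqrt n$-Lipschitz on $\D^n$. If $X\le1/4$, then $1+V\ge(1+V(w))/2$ on the segment from $w$ to $w'$, and \eqref{E:taylor} follows from \eqref{E:derivatives} by Taylor's formula. If $X>1/4$, it follows from $|F|\le1$ and $|DF(w)(w'-w)|\lesssim X$.
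\end{proof}

\medskip
\textbf{Notation.} An inequality $A\lesssim B$ hides a constant that is independent of $n$, of the truncation and of the functions. Constants that may depend on $n$ occur only in Section~\ref{S:example} and are marked by a subscript. The Hardy--Littlewood maximal operator is denoted by $M$. Averages and convolutions act on vector-valued functions componentwise.

\section{Proof of Proposition~\ref{P:line}: an estimate on the line}\label{S:line}

We use the $T(1)$ theorem of David and Journ\'e~\cite{DJ} in its local testing form; see, for instance,~\cite{LM}.

\begin{theorem}\label{T:T1}
Let $H$ be a bounded function on $\R^2$ which vanishes when $|z-z'|$ is large. Suppose that $|H(z,z')|\le A/|z-z'|$ and that
\[
|H(z+\epsilon,z')-H(z,z')|+|H(z,z'+\epsilon)-H(z,z')|\le \frac{A|\epsilon|^\gamma}{|z-z'|^{1+\gamma}}
\]
for $|\epsilon|\le|z-z'|/2$. Put $B(u,v)=\iint H(z,z')u(z)v(z')\,dz\,dz'$. Suppose that $|B(\one_I,v)|+|B(v,\one_I)|\le A|I|$ for all intervals $I$ and all $|v|\le\one_I$. Then $|B(u,v)|\le C_{p,\gamma}A\|u\|_p\|v\|_{p'}$ for $1<p<\infty$.
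\end{theorem}

The testing condition will come from the next lemma. Its proof is a telescoping argument of Bellman function type.

\begin{lemma}\label{L:bellman}
Let $a:\R\to\D^n$ vanish outside an interval of length $\ell$, and let $L_t(x)=F(m_{x,x+t}a)$. Then
\[
\int_\R\Big(\int_0^\infty|\wh{L_t}(\xi)|\min(1,|t\xi|)\,\frac{dt}t\Big)^2d\xi\lesssim n\ell .
\]
\end{lemma}

\begin{proof}
Let $G(w)=1/(1+V(w))$. This is a convex increasing function of $|w|^2$, so
\begin{equation}\label{E:convex}
G(w')-G(w)\ge\frac{|w'|^2-|w|^2}{(1+V(w))^2}=\frac{2\operatorname{Re}\langle w,w'-w\rangle+|w'-w|^2}{(1+V(w))^2}.
\end{equation}
In particular, $G$ is convex on $\D^n$. By Jensen's inequality, the function
\[
E(t)=\int_\R\big(G(m_{x,x+t}a)-G(0)\big)\,dx
\]
satisfies $0\le E(t)\le\ell$.

Fix $0<\tau\le1/2$. Cut $I=[x,x+t]$ into intervals $I'$ and $I''$ of lengths $\tau t$ and $(1-\tau)t$, with $I'$ either always on the left or always on the right. The averages of $a$ over these intervals satisfy $w_I=\tau w_{I'}+(1-\tau)w_{I''}$. Apply \eqref{E:convex} at $w=w_I$ with $w'=w_{I'}$ and $w'=w_{I''}$, and take the weighted mean, in which the linear terms cancel. With \eqref{E:taylor} this gives
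\[
|F(w_{I''})-F(w_I)|^2\lesssim n\big(\tau G(w_{I'})+(1-\tau)G(w_{I''})-G(w_I)\big).
\]
The integral in $x$ of the right-hand side is $n(\tau E(\tau t)+(1-\tau)E((1-\tau)t)-E(t))$. For $0<s<1$, the integral of $E(st)-E(t)$ against $dt/t$ over any compact subinterval of $(0,\infty)$ is at most $\ell\log(1/s)$. Therefore
\begin{equation}\label{E:cut}
\int_0^\infty\!\!\int_\R|F(w_{I''})-F(w_I)|^2\,dx\,\frac{dt}t\lesssim n\ell\,\tau\log\frac e\tau\lesssim n\ell\,\tau^{1/2}.
\end{equation}

We draw two consequences. Taking $\tau=1/2$, we get
\begin{equation}\label{E:dilate}
\int_0^\infty\|L_t-L_{2t}\|_2^2\,\frac{dt}t\lesssim n\ell .
\end{equation}
Comparing both $[x,x+t]$ and its translate by $\tau t$ with their intersection, we get
\[
\int_0^\infty\|L_t(\cdot+\tau t)-L_t\|_2^2\,\frac{dt}t\lesssim n\ell\,\tau^{1/2}.
\]
We integrate the last inequality against $\tau^{-5/4}d\tau$ over $(0,1/2]$ and use Plancherel's identity. Since $\int_0^{1/2}|e^{2\pi i\tau s}-1|^2\tau^{-5/4}d\tau\gtrsim|s|^{1/4}$ for $|s|\ge1$, the quantities
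\[
N_j=\Big(\iint_{2^j\le|t\xi|<2^{j+1}}|\wh{L_t}(\xi)|^2\,d\xi\,\frac{dt}t\Big)^{1/2}
\]
satisfy $N_j\lesssim2^{-j/8}\sqrt{n\ell}$ for $j\ge0$. By \eqref{E:dilate}, $N_j\le N_{j+1}+O(\sqrt{n\ell})$ for all $j$, so $N_j\lesssim|j|\sqrt{n\ell}$ for $j<0$. By the inequalities of Minkowski and Cauchy--Schwarz, the square root of the expression in the lemma is at most a multiple of $\sum_j\min(1,2^j)N_j\lesssim\sqrt{n\ell}$.
\end{proof}

\begin{lemma}\label{L:line}
Let $(\kappa_k)$ be a finite family of functions on $\R$. Suppose that $\kappa_k$ is supported in $[2^{k-1},2^{k+1}]$, that $|\kappa_k|\le2^{-k}$, and that $|\kappa_k(t)-\kappa_k(t')|\le2^{-k}(2^{-k}|t-t'|)^\gamma$. Consider the form
\begin{equation}\label{E:line-form}
\sum_k\iint_{\R^2}\kappa_k(y-x)\prod_{l=1}^nm_{x,y}a_l\,\big[f(y)g(x)-m_{x,y}f\,m_{x,y}g\big]\,dx\,dy .
\end{equation}
Select any two of the functions $a_1,\dots,a_n,f,g$, and let the others be bounded by $1$. Then \eqref{E:line-form} is bounded on $L^p\times L^{p'}$ in the selected functions, with norm $\lesssim\sqrt n$.
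\end{lemma}

\begin{proof}
\emph{Kernel estimates.} We claim that the $k$-th term has a kernel $H_k(z,z')$ in the selected functions which is supported in $|z-z'|\le2^{k+1}$ and is $O(2^{-k})$. We also claim that moving either variable by $|\epsilon|\le|z-z'|/2$ changes $H_k$ by $O(\sqrt n\,2^{-k}(2^{-k}|\epsilon|)^\gamma)$. Summation in $k$ then gives the kernel estimates of Theorem~\ref{T:T1} with $A\lesssim\sqrt n$.

We treat the two terms in the bracket separately. Let $L(x,y)$ be a product of at most $n$ averages $m_{x,y}a_l$ with $|a_l|\le1$. If $y-x$ stays comparable to $2^k$, then moving $x$ or $y$ by $\epsilon$ changes $L$ by
\begin{equation}\label{E:holder}
O\big(\min(1,n2^{-k}|\epsilon|)\big)=O\big(\sqrt n\,(2^{-k}|\epsilon|)^\gamma\big),
\end{equation}
because $\gamma\le1/2$. There are three cases.

If both selected functions are evaluated at endpoints, the kernel is $\kappa_k(y-x)L(x,y)$, and the claim follows from \eqref{E:holder}.

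If one is averaged, with variable $z$, and the other is evaluated at an endpoint, say at $x$, the kernel is
\[
\one_{z>x}\int_z^\infty\frac{\kappa_k(y-x)}{y-x}L(x,y)f(y)\,dy .
\]
Off the diagonal this is $O(2^{-2k})$-Lipschitz in $z$, and \eqref{E:holder} gives the claim in $x$.

If both are averaged, the kernel is
\[
\iint_{x<\min(z,z'),\ y>\max(z,z')}\frac{\kappa_k(y-x)}{(y-x)^2}\Phi(x,y)\,dx\,dy
\]
with $|\Phi|\le1$. This is $O(2^{-2k})$-Lipschitz in both variables.

\emph{Testing conditions.} Let the selected functions be bounded by $1$ and supported in an interval $I$. The terms with $2^k>|I|$ contribute $O(|I|)$, since $|H_k|\lesssim2^{-k}$. We discard them. The remaining terms involve only the values of the functions on $5I$.

Suppose first that $f$ and $g$ are selected, with $f=\one_I$. We may assume that $a=(a_1,\dots,a_n)$ vanishes outside $5I$. Replacing $f$ by the constant $1$ changes the form by at most a multiple of $\int_I\int_{5I\setminus I}|z-z'|^{-1}dz\,dz'\lesssim|I|$. After this replacement the form is
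\[
\int_0^\infty\sum_k\kappa_k(t)\int_\R L_t(x)\big(g(x)-m_{x,x+t}g\big)\,dx\,dt .
\]
Here $\sum_k|\kappa_k(t)|\lesssim1/t$, and the operator $g\mapsto g-m_{\cdot,\cdot+t}g$ has a multiplier of size $O(\min(1,|t\xi|))$. Plancherel's identity and Lemma~\ref{L:bellman} bound the form by a multiple of $\sqrt{n|I|}\,\|g\|_2\le\sqrt n\,|I|$. The case $g=\one_I$ follows by reflection. Theorem~\ref{T:T1} now proves the lemma for the pair $f,g$, and for every finite family $(\kappa_k)$.

For any other pair, we multiply $f$ and $g$ by $\one_{5I}$ and apply the case just proved, with $p=2$, to the terms with $2^k\le|I|$. This bounds them by a multiple of $\sqrt n\,|I|$, and Theorem~\ref{T:T1} applies again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:line}]
Write $y-x=t\theta$ in polar coordinates, and $x=x'+s\theta$ with $x'\perp\theta$. For fixed $\theta$ and $x'$, the integral in $s$ and $t$ is the form \eqref{E:line-form}, applied to the restrictions of the functions to the line $x'+\R\theta$, with $\kappa_k(t)=K_k(t\theta)t^{d-1}\one_{t>0}$. By \eqref{E:Kk}, these kernels satisfy the hypotheses of Lemma~\ref{L:line} up to a factor $O(\omega(\theta))$. We apply the lemma, use H\"older's inequality in $x'$, and integrate in $\theta$.
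\end{proof}

\section{Proof of Proposition~\ref{P:symmetric}: square functions and a weighted Carleson estimate}\label{S:symmetric}

Let $\varphi(x)=c_d\exp(-\sqrt{1+|x|^2})$, normalized to have integral $1$. This is a Schwartz function with $|\nabla\varphi|\le\varphi$ and $\varphi(x+y)\le e^{|y|}\varphi(x)$. Put $\varphi_k=2^{-kd}\varphi(2^{-k}\cdot)$ and $P_ku=\varphi_k*u$. For $h$ in the annulus $\A=\{1/2\le|h|\le2\}$ define
\begin{align*}
A_{k,h}u(z)&=\int_{-1/2}^{1/2}u(z+2^ksh)\,ds,\\
D_{k,h}u(z)&=\int_{-1/2}^{1/2}\operatorname{sgn}(s)\big(\tfrac12-|s|\big)u(z+2^ksh)\,ds .
\end{align*}
Integration by parts in $s$ shows that, in the sense of distributions,
\begin{equation}\label{E:parts}
A_{k,h}u-u=2^kh\cdot\nabla D_{k,h}u .
\end{equation}
We measure the oscillation of $u$ at scale $2^k$ by
\[
o_k[u](z,h)=|A_{k,h}u(z)-P_ku(z)|+|D_{k,h}u(z)|+2^k|\nabla P_ku(z)| .
\]
This quantity is unchanged if a constant is added to $u$.

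\subsection{Estimates for separated scales}\label{sub:separated}
Throughout this subsection, $N\ge1$ is an integer, $\mu$ is a probability measure on $\A$ with density at most $2^N$, and $\K$ is a finite set of integers any two of which differ by at least $N$. No constant depends on $N$, $\mu$ or $\K$. Norms on $\R^d\times\A$ are taken with respect to $dz\,d\mu(h)$. We write
\[
Su=\Big(\sum_{k\in\K}o_k[u]^2\Big)^{1/2}.
\]
For a dyadic cube $Q$, we let $S_Qu$ be the same expression restricted to those $k$ for which $2^k$ is at most the side length of $Q$.

\begin{lemma}\label{L:square}
If $1<q<\infty$, then $\|Su\|_{L^q(\R^d\times\A)}\lesssim_q\|u\|_q$.
\end{lemma}

\begin{proof}
Let $T_{k,h}$ be one of the operators $A_{k,h}-P_k$, $D_{k,h}$ and $2^k\partial_lP_k$. Let $\alpha$ be a smooth function on $\R^d$ which equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Let $\Pi_k$ have multiplier $\alpha(2^k\xi)$, and put $\Delta_k=\Pi_{k-1}-\Pi_k$. For each $k$ we split
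\[
u=\Pi_ku+\sum_{0\le j<N}\Delta_{k-j}u+\sum_{j\ge N}\Delta_{k-j}u .
\]

\emph{Low frequencies.} The operator $T_{k,h}\Pi_k$ is convolution with the dilate by $2^k$ of a Schwartz function of integral zero, whose seminorms are bounded uniformly in $h$. The Littlewood--Paley inequality bounds the corresponding square function on $L^q(\R^d)$ for each $h$.

\emph{Middle frequencies.} We have $|T_{k,h}v|\lesssim M_hv+Mv$, where $M_h$ is the one-dimensional maximal operator in the direction $h$. The Fefferman--Stein inequality for $M$, and for $M_h$ on each line, gives
\begin{equation}\label{E:FS}
\Big\|\Big(\sum_k|T_{k,h}v_k|^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_k|v_k|^2\Big)^{1/2}\Big\|_q
\end{equation}
uniformly in $h$. Take $v_k=\sum_{0\le j<N}\Delta_{k-j}u$. The blocks $\{k-j:0\le j<N\}$, $k\in\K$, are disjoint. So for every choice of signs, $\sum_{k\in\K}\pm v_k=\sum_l\varepsilon_l\Delta_lu$ with $\varepsilon_l\in\{0,\pm1\}$. By Mikhlin's theorem this function has $L^q$ norm $\lesssim\|u\|_q$. By Khintchine's inequality, the same bound holds for the right-hand side of \eqref{E:FS}.

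\emph{High frequencies.} Fix $j\ge N$. By \eqref{E:FS} and the Littlewood--Paley inequality, the map $u\mapsto(T_{k,h}\Delta_{k-j}u)_{k\in\K}$ is bounded from $L^q(\R^d)$ to $L^q(\R^d\times\A;\ell^2)$ for all $1<q<\infty$, uniformly in $j$. The multiplier of $T_{0,h}$ is $O((1+|h\cdot\xi|)^{-1})$. For $2^j\le|\xi|\le2^{j+2}$ we have
\[
\int_\A\frac{d\mu(h)}{(1+|h\cdot\xi|)^2}\le2^N\int_\A\frac{dh}{(1+|h\cdot\xi|)^2}\lesssim2^{N-j}.
\]
By scaling and Plancherel's identity, the norm of the map for $q=2$ is $O(2^{(N-j)/2})$. Interpolation gives the bound $O(2^{c_q(N-j)})$ with $c_q>0$ for each $q$, and we sum over $j\ge N$.
\end{proof}

\begin{lemma}\label{L:local}
Let $Q$ be a dyadic cube of side length $2^k$, let $z_0\in Q$ and $c\in\C$, and let $u$ be bounded. If $1<q<\infty$, then
\[
\|S_Qu\|_{L^q(Q\times\A)}^q\lesssim_q|Q|\,P_k(|u-c|^q)(z_0).
\]
\end{lemma}

\begin{proof}
Write $u-c=u_1+u_2$ with $u_1=(u-c)\one_{3Q}$. Since $\varphi_k(z_0-\cdot)\gtrsim|Q|^{-1}$ on $3Q$, Lemma~\ref{L:square} gives the bound for $u_1$.

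Let $z\in Q$ and $j\le k$. Then $A_{j,h}u_2(z)=D_{j,h}u_2(z)=0$. For $y\notin3Q$ we have
\[
\varphi_j(z-y)\lesssim2^{j-k}\varphi_k(z-y)\lesssim2^{j-k}\varphi_k(z_0-y).
\]
Hence $o_j[u_2](z,h)\lesssim2^{j-k}P_k(|u-c|)(z_0)$. We sum the squares in $j$ and apply Jensen's inequality.
\end{proof}

Applied to each of $n$ bounded functions, Lemma~\ref{L:local} gives a Carleson estimate with constant $O(n)$. The weight from Lemma~\ref{L:product} removes this factor. For $a=(a_1,\dots,a_n):\R^d\to\D^n$, put
\[
b_k(z,h)=\frac{\sum_{l=1}^no_k[a_l](z,h)^2}{(1+V(P_ka(z)))^2}.
\]

\begin{lemma}\label{L:carleson}
If $Q_0$ is a dyadic cube of side length $2^{k'}$, then
\[
\int_{Q_0}\int_\A\sum_{k\in\K,\ k\le k'}b_k\,d\mu\,dz\lesssim|Q_0| .
\]
\end{lemma}

\begin{proof}
For $m\ge0$, call a dyadic cube $Q\subset Q_0$ of side length $2^k$ \emph{$m$-good} if $V(P_ka(z_0))<2^m$ for some $z_0\in Q$. In that case, with $c=P_ka(z_0)$,
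\[
\sum_{l=1}^nP_k(|a_l-c_l|^2)(z_0)=P_k(|a|^2)(z_0)-|c|^2\le V(c)<2^m .
\]
Lemma~\ref{L:local} with $q=2$ gives $\sum_l\|S_Qa_l\|_{L^2(Q\times\A)}^2\lesssim2^m|Q|$.

If $z\in Q_0$, $k\le k'$ and $V(P_ka(z))<2^m$, then $z$ lies in a maximal $m$-good cube of side length at least $2^k$. The maximal $m$-good cubes are disjoint. Since $(1+V)^{-2}\lesssim\sum_{m\ge0}4^{-m}\one_{V<2^m}$, the integral in the lemma is at most a multiple of $\sum_{m\ge0}4^{-m}2^m|Q_0|$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:symmetric}}
The form $\mathcal M$ is symmetric. We may therefore call the two distinguished functions $f$ and $g$, and collect the others into $a:\R^d\to\D^n$. Put $W=(a,f,g)$ and $\Psi(w,u,v)=F(w)uv$. In the variables $z=(x+y)/2$ and $h=2^{-k}(y-x)$,
\[
\mathcal M=\sum_k\int_\A2^{kd}K_k(2^kh)\int_{\R^d}\Psi(A_{k,h}W)\,dz\,dh .
\]

\emph{Step 1: using the cancellation.} We expand $\Psi$ around $P_kW(z)$ and write
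\begin{multline*}
\Psi(A_{k,h}W)=\Psi(P_kW)+D\Psi(P_kW)(W-P_kW)\\
+D\Psi(P_kW)(A_{k,h}W-W)+\mathcal R_k,
\end{multline*}
where $\mathcal R_k$ is the second order Taylor remainder. Each term is integrable in $z$, because $P_kf$ and $P_kg$ decay exponentially. The first two terms do not depend on $h$, so they drop out, as $K_k$ has integral zero. By \eqref{E:parts}, the integral in $z$ of the third term equals
\begin{equation}\label{E:hessian}
-\int_{\R^d}D^2\Psi(P_kW)\big(2^kh\cdot\nabla P_kW,\;D_{k,h}W\big)\,dz .
\end{equation}
If $P_kW=(w,u,v)$ and $A_{k,h}W=(w',u',v')$, then
\begin{align*}
\mathcal R_k={}&\big(F(w')-F(w)-DF(w)(w'-w)\big)uv\\
&+\big(F(w')-F(w)\big)\big((u'-u)v+u(v'-v)\big)+F(w')(u'-u)(v'-v).
\end{align*}
We use Lemma~\ref{L:product} for the terms of second order in $F$. For those of first order we use the trivial bounds $|DF(w)\xi|\le\sum_l|\xi_l|$ and $|F(w')-F(w)|\le\sum_l|w_l'-w_l|$. Both $\mathcal R_k$ and the integrand of \eqref{E:hessian} are then dominated by a multiple of
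\[
\mathcal E_k=n\,b_k|P_kf||P_kg|+\sum_{l=1}^no_k[a_l]\big(o_k[f]|P_kg|+|P_kf|\,o_k[g]\big)+o_k[f]\,o_k[g].
\]
By \eqref{E:Kk},
\begin{equation}\label{E:positive}
|\mathcal M|\lesssim\sum_k\int_\A\omega(h/|h|)\int_{\R^d}\mathcal E_k\,dz\,dh .
\end{equation}

\emph{Step 2: separating the scales.} Normalize $\|\omega\|_{L\log L}=1$. Let $\omega_0=\omega\one_{\omega\le1}$, and let $\omega_m=\omega\one_{2^{m-1}<\omega\le2^m}$ for $m\ge1$. Let $c_m$ be the mass of the measure $(\omega_m(h/|h|)+4^{-m})\,dh$ on $\A$, and let $\mu_m$ be this measure divided by $c_m$. Then $\sum_m(m+1)c_m\lesssim1$. Since $c_m\gtrsim4^{-m}$, the density of $\mu_m$ is at most $2^{N_m}$ for an integer $1\le N_m\lesssim m+1$.

In \eqref{E:positive} we bound $\omega(h/|h|)\,dh$ by $\sum_mc_m\mu_m$. For each $m$ we split the indices $k$ into $N_m$ residue classes. Since $\sum_mN_mc_m\lesssim1$, it remains to prove that
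\begin{equation}\label{E:goal}
\sum_{k\in\K}\int_{\R^d}\int_\A\mathcal E_k\,d\mu\,dz\lesssim n\|f\|_p\|g\|_{p'}
\end{equation}
for $\mu$ and $\K$ as in Subsection~\ref{sub:separated}.

\emph{Step 3: the three terms of $\mathcal E_k$.} By H\"older's inequality and Lemma~\ref{L:square}, the last term contributes $O(\|f\|_p\|g\|_{p'})$.

For a dyadic cube $Q$ of side length $2^k$, put $g_Q=\sup_Q|P_kg|$, and define $f_Q$ likewise. Then $g_Q\lesssim\inf_QMg$ and $f_Q\lesssim\inf_QMf$. By Lemma~\ref{L:carleson} and the Carleson embedding theorem, the first term contributes at most a multiple of $n\int Mf\,Mg\lesssim n\|f\|_p\|g\|_{p'}$.

The middle term is a sum of $2n$ expressions. By symmetry, it suffices to bound
\[
Y=\sum_{k\in\K}\int_{\R^d}\int_\A o_k[a_l]\,o_k[f]\,|P_kg|\,d\mu\,dz
\]
by a multiple of $\|f\|_p\|g\|_{p'}$. For $m\in\Z$, let $\mathcal Q_m$ be the family of maximal dyadic cubes with $g_Q>2^m$. Their union is contained in $\{Mg>c2^m\}$. Fix $1<q<p$ and put $H(z)=\|Sf(z,\cdot)\|_{L^p(\mu)}$, so that $\|H\|_p\lesssim\|f\|_p$ by Lemma~\ref{L:square}. Lemma~\ref{L:local} gives $\|S_Qa_l\|_{L^{q'}(Q\times\A)}\lesssim|Q|^{1/q'}$. Hence
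\begin{align*}
Y&\lesssim\sum_m2^m\sum_{Q\in\mathcal Q_m}\int_Q\int_\A S_Qa_l\cdot Sf\,d\mu\,dz
\lesssim\sum_m2^m\sum_{Q\in\mathcal Q_m}|Q|\Big(\frac1{|Q|}\int_QH^q\Big)^{1/q}\\
&\lesssim\int_{\R^d}Mg\cdot\big(M(H^q)\big)^{1/q}\lesssim\|g\|_{p'}\|f\|_p .
\end{align*}
This proves \eqref{E:goal}, and with it Proposition~\ref{P:symmetric}. \qed

\section{Proof of Proposition~\ref{P:example}: examples}\label{S:example}

We superpose $n$ square waves of widely separated frequencies, so that $(m_{x,y}a)^n$ changes sign $n$ times as $|x-y|$ decreases. The sign changes give $n$ contributions, which we align if $\Omega$ is not odd, and which behave like independent random variables if $\Omega$ is odd.

\emph{Preliminaries.} For a unit vector $e$, put
\[
\mathfrak m(e)=\int_{\Sp}\Omega(\theta)\log\frac1{|e\cdot\theta|}\,d\theta,\qquad
\mathfrak s(e)=\int_{e\cdot\theta>0}\Omega(\theta)\,d\theta .
\]
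The first integral converges absolutely because $\Omega\in L\log L$. The Fourier transforms of the even and odd parts of $\operatorname{p.v.}K$ are homogeneous of degree zero, and on the sphere they equal $\mathfrak m$ and $-i\pi\mathfrak s$; see \cite[Section 5.2]{Grafakos}. By Fubini's theorem, $\mathfrak m$ has integral zero over the sphere.

Let $\varsigma$ be the $1$-periodic function equal to $1$ on $[0,1/2)$ and to $-1$ on $[1/2,1)$. Let $\sigma(v,s)$ be its average over the interval with endpoints $v$ and $v+s$, so that $|\sigma(v,s)|\le1/(2|s|)$. For $n\ge3$, put
\[
\Gamma(v,s)=\Big(\cos\frac\pi n+i\sigma(v,s)\sin\frac\pi n\Big)^n,\qquad \rho=\Big(\cos\frac\pi n\Big)^n .
\]
Then $|\Gamma|\le1$ and $\rho^n\gtrsim1$. Moreover, $\Gamma(v,s)=-1$ if $|s|<\operatorname{dist}(v,\Z/2)$, and $|\Gamma(v,s)-\rho|\le\pi|\sigma(v,s)|\lesssim1/|s|$. The functions
\[
J_\pm(v)=\int_0^\infty\big(\Gamma(v,\pm s)+\one_{s<1}-\rho\one_{s\ge1}\big)\frac{ds}s
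\]
therefore satisfy $|J_\pm(v)|\lesssim\log(1/\operatorname{dist}(v,\Z/2))$. The difference $J=J_+-J_-$ has mean zero over a period, because $\Gamma(v,-s)=\Gamma(v-s,s)$.

\emph{The construction.} Let $Q$ be a unit cube and let $e_1,\dots,e_n$ be unit vectors, to be chosen below. For a large integer $\lambda$, put $y_l=\lambda^le_l$ and
\[
a(x)=\exp\Big(\frac{i\pi}n\sum_{l=1}^n\varsigma(y_l\cdot x)\Big).
\]
We claim that, for fixed $n$ and $\lambda\to\infty$, the function \eqref{E:u} satisfies
\begin{equation}\label{E:asymptotic}
u(x)=\sum_{l=1}^n(-1)^{l-1}\rho^{n-l}\big(\mathfrak s(e_l)J(y_l\cdot x)-(1+\rho)\mathfrak m(e_l)\big)+o(1)
\quad\text{in }L^1(Q).
\end{equation}

Let $\eta(x)=\min_l\operatorname{dist}(y_l\cdot x,\Z/2)$. The function $a$ is constant on the ball of radius $\lambda^{-n}\eta(x)$ about $x$. As $\Omega$ has mean zero, the truncated integrals in \eqref{E:u} are eventually constant in $r$, and they are $O_n(\log(\lambda/\eta(x)))$. For $x$ uniformly distributed in $Q$, each $y_l\cdot x$ has a bounded density modulo $1$. It follows that the limit \eqref{E:u} exists in $L^1(Q)$. It also follows that the set $\{\eta\le\lambda^{-1/2}\}$ contributes $o(1)$ to the $L^1(Q)$ norms of both sides of \eqref{E:asymptotic}. From now on we assume that $\eta(x)>\lambda^{-1/2}$. The region $|h|\le\lambda^{-n-1/2}$ then contributes nothing to $u(x)$.

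Call $\theta\in\Sp$ \emph{good} if $|e_l\cdot\theta|\ge\lambda^{-1/4}$ for all $l$. The set $Z$ of remaining directions satisfies
\begin{equation}\label{E:bad}
\int_Z|\Omega(\theta)|\Big(\log\lambda+\sum_l\log\frac1{|e_l\cdot\theta|}\Big)d\theta\to0,
\end{equation}
since $\log\lambda\le4\sum_l\log(1/|e_l\cdot\theta|)$ on $Z$ and the measure of $Z$ tends to zero.

Let $h=t\theta$, where $\theta$ is good and $t<1$ lies in the range $\lambda^{-l-1/2}<t\le\lambda^{-l+1/2}$ for some $0\le l\le n$. Put $\beta_j=y_j\cdot h$ and $\beta_0=0$. The function $a$ is a product of $n$ factors, which we examine on the segment from $x$ to $x+h$.

The factors with $j<l$ are constant there, since $|\beta_j|\le\lambda^{-1/2}$. The $n$-th power of each of them is $-1$.

For $j>l$ we have $|\beta_j|\ge\lambda^{1/4}$ and $|\beta_j|\ge\lambda^{3/4}|\beta_{j-1}|$. The product of the first $j-1$ factors is a step function on the segment, with $O_n(1+|\beta_{j-1}|)$ jumps. The $j$-th factor is periodic, runs through $|\beta_j|$ periods, and has mean $\cos(\pi/n)$. Replacing it by its mean changes the average of the product of the first $j$ factors by $O_n((1+|\beta_{j-1}|)/|\beta_j|)=O_n(\lambda^{-1/4})$.

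We make this replacement for $j=n,n-1,\dots,l+1$ and raise to the power $n$. Up to an error $O_n(\lambda^{-1/4})$, we obtain
\[
(m_{x,x+h}a)^n=
\begin{cases}
\rho^n,&l=0,\\
(-1)^{l-1}\rho^{n-l}\,\Gamma(y_l\cdot x,\beta_l),&1\le l\le n.
\end{cases}
\]
Each range of $t$ has $dt/t$-measure at most $\log\lambda$, so the error integrates to $o(1)$. For $l\ge1$, write $e_l\cdot\theta=\pm\tau$ with $\lambda^{-1/4}\le\tau\le1$, and put $v=y_l\cdot x$. The integral of $\Gamma(v,\beta_l)$ against $dt/t$ over the $l$-th range is
\[
\int_{\tau\lambda^{-1/2}}^{\tau\lambda^{1/2}}\Gamma(v,\pm s)\frac{ds}s
=J_\pm(v)+(1+\rho)\log\tau+\frac{\rho-1}2\log\lambda+O(\lambda^{-1/4}).
\]
We multiply by $\Omega(\theta)$ and integrate over the sphere. By \eqref{E:bad} and the bound $|J_\pm(v)|\lesssim\log\lambda$, the directions in $Z$ contribute $o(1)$, both to $u(x)$ and to the main terms. The terms independent of $\theta$, including the one with $l=0$, integrate to zero. Since $\int_{e\cdot\theta<0}\Omega=-\mathfrak s(e)$, this proves \eqref{E:asymptotic}.

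\emph{The case when $\Omega$ is not odd.} Now $\mathfrak m$ is not zero almost everywhere, but it has integral zero. So there are a unimodular constant $\zeta$ and unit vectors $e_\pm$ with $\pm\operatorname{Re}(\zeta\mathfrak m(e_\pm))>0$. Take $e_l=e_+$ for even $l$ and $e_l=e_-$ for odd $l$, and let $Q=[0,1]^d$. As $J$ is periodic with mean zero, $\int_QJ(y_l\cdot x)\,dx\to0$. By \eqref{E:asymptotic},
\[
\lim_{\lambda\to\infty}\operatorname{Re}\Big(\zeta\int_Qu\Big)=(1+\rho)\sum_{l=1}^n\rho^{n-l}\,|\operatorname{Re}(\zeta\mathfrak m(e_l))|\ge c\,n,
\]
where $c>0$ depends only on $\Omega$. It remains to take $\lambda$ large.

\emph{The case when $\Omega$ is odd.} Now $\mathfrak m=0$ and $\mathfrak s(e)\ne0$ for some $e$. Take every $e_l$ equal to $e$, and let $Q$ be a unit cube with an edge parallel to $e$. Each $y_l\cdot x$ is uniformly distributed modulo $1$. By Weyl's criterion, their joint distribution tends to the uniform distribution on $(\R/\Z)^n$ as $\lambda\to\infty$. Approximating $J$ in $L^1$ by continuous functions, we deduce from \eqref{E:asymptotic} that
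\[
\lim_{\lambda\to\infty}\|u\|_{L^1(Q)}=|\mathfrak s(e)|\;\mathbb E\Big|\sum_{l=1}^nY_l\Big|,\qquad Y_l=(-1)^{l-1}\rho^{n-l}J(v_l),
\]
where the $v_l$ are independent and uniform on $[0,1]$. The $Y_l$ have mean zero. By the inequalities of Marcinkiewicz--Zygmund and Minkowski,
\[
\mathbb E\Big|\sum_lY_l\Big|\gtrsim\mathbb E\Big(\sum_l|Y_l|^2\Big)^{1/2}\ge\Big(\sum_l(\mathbb E|Y_l|)^2\Big)^{1/2}\gtrsim\sqrt n\,\|J\|_{L^1(0,1)} .
\]

It remains to bound $\|J\|_{L^1(0,1)}$ from below for large $n$. As $n\to\infty$ we have $\Gamma\to e^{i\pi\sigma}$. By dominated convergence, for $v\notin\Z/2$,
\[
\operatorname{Re}J(v)\to J_\infty(v):=\int_0^\infty\big(\cos\pi\sigma(v,s)-\cos\pi\sigma(v,-s)\big)\frac{ds}s .
\]
Let $0<v<1/4$. The expression in parentheses vanishes for $s\le v$ and equals $\cos(2\pi v/s)-1$ for $v\le s\le1/4$. For $s>1/4$ it is $O(1/s)$, and it tends to zero as $v\to0$ because $\sigma(0,-s)=-\sigma(0,s)$. Hence
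\[
\lim_{v\to0^+}J_\infty(v)=\int_0^1\frac{\cos2\pi y-1}y\,dy<0 .
\]
Fatou's lemma gives $\liminf_{n\to\infty}\|J\|_{L^1(0,1)}\ge\|J_\infty\|_{L^1(0,1)}>0$. This completes the proof of Proposition~\ref{P:example}. \qed

\end{document}
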